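\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{a4,parskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\begin{center}
\LARGE{\textbf{On the modularity of Calabi-Yau threefolds with $h^{1,2}=1$}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
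\end{center}

\vspace{0.7cm}
\begin{small}
Abstract. We prove that every Calabi-Yau threefold over $\Q$ with $h^{1,2}=1$ is modular. Its $L$-series either comes from two newforms of weights 4 and 2, or is the spinor $L$-series of a paramodular newform of weight 3. There is no hypothesis on the reduction at any prime or on any residual representation. The result also applies to the essential part of the middle cohomology of every fibre product of semi-stable rational elliptic surfaces for which this part has dimension at most four. For the proof, we establish an automorphy lifting theorem which allows $p=2$ and trivial residual representation, and we use it to remove the odd primes from the conductor.
\end{small}

\section{Introduction}

Rigid Calabi-Yau threefolds over $\Q$ are modular as a consequence of Serre's conjecture (cf.\ \cite{KW}, \cite{GY}). Most non-rigid examples have been treated by splitting $\HH^3$ into two-dimensional pieces. Sch\"utt \cite{S} did this for fibre products involving the modular elliptic surface $S_1(5)$ or the Hesse pencil, and his remaining conjecture was verified in \cite{CS}. Further examples appear in \cite{HV} and \cite{Du}, and over a real quadratic field in \cite{DPS}.

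These varieties are special members of families. For instance, Sch\"utt twists the self fibre product of $S_1(5)$ so that three cusps remain common to both factors. With two common cusps one obtains a one-parameter family, and a four-dimensional Galois representation which in general does not split. Such representations are potentially automorphic \cite{BLGGT}. Concerning modularity over $\Q$, Dummigan and Tornar\'ia \cite{DT} prove it modulo 5 for one threefold, and they report on individual examples settled by the Faltings-Serre method. The lifting theorems of \cite{BCGP} are also relevant, but they require ordinary representations with large residual image. In this paper we prove modularity for all threefolds over $\Q$ whose middle cohomology has Hodge numbers $(1,1,1,1)$ (Theorem 10), and for the fibre products (Theorem 11).

The strategy of killing ramification is that of Khare and Wintenberger \cite{KW}. We use auxiliary primes as in \cite{KLS} and eigenvarieties as in \cite{NT2}, and we end with a discriminant bound in the manner of Tate (cf.\ \cite{MT}). This requires a lifting theorem without residual hypothesis, which allows arbitrary de Rham behaviour at $p$ (Theorem 4). Its local part combines Harris' tensor product trick (cf.\ \cite{BLGGT}) with Kisin's idea of connecting representations through their integral models. It was also suggested by the local constancy results of \cite{BLZ} and by the theory of Coates and Greenberg. Its global part builds on the Taylor-Wiles method up to bounded torsion of Pan \cite{P} and Newton-Thorne \cite{NT1}, and on the relative lifting method of \cite{FKP}. Thorne \cite{T2} uses Hensel's lemma, with constants insensitive to base change, to compare representations which are very close. We apply the same principle along a path.

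We use Arthur's classification for $\mathrm{SO}_5$ \cite{A}, \cite{Ta} in sections 6.1, 7.1 and 7.3. The results on which it was conditional are supplied by the preprints \cite{AGIKMS} and \cite{HD}. Our method needs distinct Hodge-Tate weights, so it says nothing about irreducible pieces with $h^{1,2}\geq2$.

\section{The fibre products}

Let $Y,Y'$ be semi-stable rational elliptic surfaces with section over $\mathbb{P}^1_\Q$, with sets of cusps $S,S'$. Let $\tilde W$ be a projective resolution of the nodes of their fibre product. Put $d=1$ if the generic fibres are geometrically isogenous, and $d=0$ otherwise. Above a cusp of only one factor, the fibre has the shape $E\times I_n$. Restriction to the components $E\times\mathbb{P}^1$ which miss the 0-section gives an exact sequence
\begin{equation}\label{UV}
0\to U\to \HH^3_{\text{\'et}}(\tilde W_{\bar\Q},\Q_\ell)\to V\to0
\end{equation}
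(cf.\ \cite{HV}, \cite[section 2]{S}). On the span of these components, the intersection form is a sum of tensor products of $\HH^1(E)$ with root lattices. So it is non-degenerate there, and hence also on $U$. Schoen's formula \cite[(1)]{S} gives
\begin{equation}\label{dimU}
\dim U=2\,\#(S\cup S')-8+2d .
\end{equation}
The part $V$ has Hodge types $(2,1)$ and $(1,2)$, and its Frobenius traces do not depend on $\ell$. Hence the spaces $U$ form a pure symplectic compatible system. If $\dim U=4$, its Hodge-Tate weights are $0,1,2,3$. The same holds for $\HH^3$ of any Calabi-Yau threefold with $h^{1,2}=1$, and we shall use no other property.

\section{The Galois representations}

Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, enlarged whenever convenient, with uniformizer $\varpi$. The cyclotomic character $\varepsilon$ has Hodge-Tate weight $-1$. We use the terms \emph{automorphic} (which includes cuspidal), \emph{regular} and \emph{pure} as in \cite{BLGGT}. Global representations are ramified at finitely many places.

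Over a CM field $F$, a \emph{polarized} representation is a homomorphism $r:G_{F^+}\to\cG_n(\cO)$ with multiplier $\varepsilon^{1-n}\delta_{F/F^+}^n$, as in \cite{BLGGT}. We write $\rho:G_F\to\GL_n(\cO)$ for its restriction. A symplectic representation of $G_\Q$ with multiplier $\varepsilon^{1-n}$ yields a polarized one over every CM field. We call $\rho$ \emph{large} if it is irreducible and the Zariski closure of its projective image is connected. Recall that an irreducible regular representation is either induced from a proper open subgroup or irreducible on all open subgroups.

The \emph{Jordan type} of a local representation is the conjugacy class of the monodromy operator of its Weil-Deligne representation $D$. The representation is \emph{generic} if $\mathrm{Hom}(D,D(1))=0$. Pure representations are generic. Generic lifts are smooth points of the local lifting rings (potentially semi-stable at $p$), and generic points of one irreducible component have the same inertial type and Jordan type \cite[section 3]{BG}. We also need the following results.

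\begin{enumerate}
\item[(A)] Automorphic representations are de Rham, pure and compatible with the local Langlands correspondence at all finite places. Automorphy ascends and descends along soluble extensions of totally real or CM fields which preserve irreducibility. A regular irreducible representation induced from a polarized one over a cyclic CM extension is automorphic if and only if the latter is (\cite[sections 2.1, 2.2]{BLGGT}, \cite{Ca}).

\item[(B)] Let $p$ be odd, $\zeta_p\notin F$, and $\bar\rho(G_{F(\zeta_p)})$ adequate. For $p\geq2n+2$, adequacy follows from irreducibility. If $\bar r$ has an ordinary automorphic lift, then all regular ordinary lifts are automorphic, and the rings of semi-stable ordinary deformations of fixed weight are finite over $\cO$. The same two conclusions hold for the lifts which lie on the same local components as a given automorphic lift that is crystalline above $p$ \cite[Thms.\ 7.1, 9.1, 10.1, 10.2]{T1}.

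\item[(C)] Let $r$ be automorphic and suppose that
\begin{itemize}
\item[$(*)$] $\rho(G_{F(\zeta_{p^\infty})})$ is irreducible, and its elements with distinct eigenvalues are Zariski dense in it.
\end{itemize}
Then $\HH^1_f(F^+,\ad r)=\HH^1_g(F^+,\ad r)=0$ in characteristic zero, for any $p$ and $\bar r$ \cite[Thm.\ A]{NT1}.
\end{enumerate}

By a \emph{system} we mean a regular compatible system $(\rho_\lambda)$ of four-dimensional semi-simple representations of $G_\Q$ with $\rho_\lambda^\vee\cong\rho_\lambda\otimes\varepsilon^3$, which is automorphic over some totally real Galois field $F'$. Its members are pure and strictly compatible. Every regular potentially automorphic representation with this duality belongs to a system \cite[proof of Thm.\ 5.5.1]{BLGGT}. If almost all members are irreducible and symplectic, then a field $F'$ exists automatically, and it can be chosen linearly disjoint from any given number field \cite[Thm.\ 5.4.1]{BLGGT}.

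The Hodge-Tate weights of a system are $\frac32\pm(a+\frac32)$ and $\frac32\pm(b+\frac12)$ with $a\geq b\geq0$. We call $(a,b)$ the \emph{weight}, so our threefolds have weight 0. A weight is \emph{spread} if consecutive Hodge-Tate weights differ by at least 4, and \emph{sufficiently spread} if these gaps are large enough for the purpose at hand.

A member which is irreducible on open subgroups is symplectic by \cite{BC}. The derived group of its monodromy group is then $\Sp_4$ or $\mathrm{Sym}^3\SL_2$, and it is large. The traces of Frobenius vanish with density zero for a large member, and with positive density for an induced one.

Now consider a reducible member. Purity of odd weight forces it to be $\sigma_1\oplus\sigma_2$ with $\sigma_i$ irreducible of dimension two, and the Hodge-Tate weights show that $\sigma_i^\vee\cong\sigma_i\otimes\varepsilon^3$. So $\sigma_i$ is either induced from an imaginary quadratic field, hence modular, or large with determinant $\varepsilon^{-3}$. For $p\geq5$ it is modular in both cases \cite{P}. If both $\sigma_i$ are modular, then all members are reducible. This gives

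\textbf{Lemma 1.}\newline
If a system has a large member, then all its irreducible members are large. These include all $p$-adic members with $p\geq5$.

\section{Local families}

Let $K/\Q_\ell$ be finite. We call two $p$-adic representations of $G_K$ \emph{linked} if, after a finite extension of $K$, they are isomorphic to the fibres at two points $y_0,y_1$ of a representation over an affinoid domain $A$. If $\ell=p$, all fibres are required to be semi-stable with the same Hodge-Tate weights. After a further extension the family is trivial modulo $p$. So this means that the two representations lie on one component of the corresponding lifting ring of the trivial representation. In particular, the relation is transitive through generic representations.

We often \emph{shrink} $A$ in order to invert a function which vanishes at neither $y_i$. This is possible because a Zariski open subset of an irreducible quasi-Stein space is irreducible, so it contains an irreducible affinoid through both points \cite{Co}.

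Let $(\Phi_i,N_i)$ be two pairs of matrices with $N_i\Phi_i=q\Phi_iN_i$ and $N_1=gN_0g^{-1}$. They are interpolated by
\begin{equation}\label{int}
g_z=1+z(g-1),\qquad N=g_zN_0g_z^{-1},\qquad \Psi_1=g_z\big((1-z)\Phi_0+zg^{-1}\Phi_1g\big)g_z^{-1}.
\end{equation}
For $\ell\neq p$ it follows that representations of the same Jordan type are linked. Indeed, we first extend $K$ until inertia is unipotent and the Frobenius matrices are close to 1.

From now on $\ell=p$. Let $V_0,V_1$ be generic de Rham representations with the same labelled Hodge-Tate weights and Jordan type. We are going to link $V_0\otimes J$ to $V_1\otimes J$ for a suitable sum of characters $J$.

\subsection{A family of Breuil-Kisin modules}

After twisting and extending $K$, the $V_i$ are semi-stable with non-negative weights, they are trivial modulo $\varpi$, and the ramification index $e$ of $K$ is even. Let $f$ be the residue degree, $W$ the Witt vectors of the residue field and $\pi$ a uniformizer. Put $\fS=(W\otimes\cO)[[u]]=\prod_\sigma\cO[[u]]$. For an embedding $\tau$ of $K$, let $u_\tau\in\fS$ be $u-\tau(\pi)$ in the factor $\sigma=\tau|_W$ and 1 in the others. Divide the embeddings above each $\sigma$ into two halves, and let $u',u''$ be the corresponding products of the $u_\tau$.

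By \cite{K}, $V_i$ has a Breuil-Kisin module with Frobenius matrix $X_i$ over $\fS$. Its elementary divisors at $u_\tau$ are given by the $\tau$-weights. Modulo $\varpi$ we have $X_i=h_i^{-1}\varphi(h_i)$ with $h_i$ invertible over $(\fS/\varpi)[1/u]$. The determinants of $h_0$ and $h_1$ have the same valuations. So after a change of basis $h_0^{-1}h_1$ is a product of elementary matrices, and there is a polynomial path $h(z)$ of invertible matrices from $h_0$ to $h_1$.

Let $J_1$ be the sum of two crystalline characters with matrix $\diag(u'^H,u''^H)$, where $H$ is large. Replace $V_i$ by $V_i\otimes J_1$, and let $n$ be the new dimension. The reductions of the new matrices $X_i$ are joined by
\[
B(z)=u^{eH/2}\,\big(h(z)^{-1}\varphi(h(z))\big)\otimes1_2 .
\]
We can factor
\[
X_i=g_0\Delta_1g_1\cdots\Delta_sg_s\qquad(g_j\in\GL_n(\fS)),
\]
where each $\Delta_j$ has the form $\diag(u_\tau,\dots,u_\tau,1,\dots,1)$. To see this, split off the maximal $\cO$-free quotient of the cokernel of $X_i$ modulo $u_\tau$, and repeat. We treat the divisors of $u'$ first. The $\Delta_j$ depend only on the weights, so they do not depend on $i$.

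Consider the affine Grassmannians of $\GL_n$ over $\cO/\varpi$, one for each $\sigma$. Chains of lattices with successive positions $\Delta_j$ form a projective variety. It maps birationally onto the Schubert variety of the sum $\mu$ of the dominant $\tau$-weights. The latter is normal \cite{F}, so the fibres are geometrically connected. Half of the entries of $\mu$ are $eH+O(1)$ and the others are $O(1)$. The exponents of the elementary divisors of $B(z)$ are $eH/2+O(1)$, with the same sum. Hence for large $H$ the whole path $B(z)$ lies in the Schubert variety, and the variety of pairs consisting of $z$ and a chain ending in $B(z)$ is connected.

Choose $N'\gg N\gg0$. Let the $g_j$ vary over the invertible elements of a finite free $\cO$-submodule of $M_n(\fS)$ which contains the factors of both $X_i$ and surjects onto $M_n(\fS/u^{N'})$. Together with $z$, they are the coordinates on a smooth affine $\cO$-scheme. Put $X=g_0\Delta_1\cdots g_s$, and let $Z$ be the reduced closed subscheme of the special fibre given by
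\[
B(z)^{-1}X\equiv1\bmod u^N .
\]
It is smooth with connected fibres over the variety of chains just considered, so it is connected. The completion along $Z$ is thus the formal spectrum of a regular domain, and the tube of $Z$ is irreducible \cite[section 2.3]{Co}. We choose an affinoid domain $A$ in the tube, containing the points $y_i$ given by $X_i$. After shrinking, $X$ has constant elementary divisors at each $u_\tau$.

Let $C=\mathbb{C}_p$, map $u$ to $[\pi^\flat]$, and let $\mathbb{A}$ be the $(p,u)$-adic completion of $A_{\inf}\otimes_{\Z_p}A^\circ$. We say that $X$ is \emph{uniformizable} if $\varphi(Y)=YX$ has an invertible solution over the $p$-adic completion of $\mathbb{A}[1/u]$. As $\varphi-1$ is surjective on $C^\flat\hot V$ for every $\F_p$-vector space $V$, solutions lift through ideals of $A^\circ$ which are nilpotent modulo $p$. So it suffices to find a solution over $Z$. There $X=B\gamma$ with $\gamma\equiv1\bmod u^N$. The contraction $T\mapsto B\varphi(T)\gamma^{-1}B^{-1}$ has a fixed point near 1, and $Y=(h\otimes1_2)T$ is a solution. Hence our family is uniformizable.

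\subsection{Adjusting Frobenius}

Let $\Phi\in\GL_n(A)$ be the matrix of $\varphi^f$ modulo $u$ on one factor, that is, the cyclic product of the $X_\sigma(0)$. At $y_i$ it comes with a monodromy operator $N_i$, but elsewhere it need not admit one of this Jordan type. We repair this by a second tensor factor.

Choose $z\in A$ with $z(y_i)=i$, and define $(\Psi_1,N)$ by \eqref{int} after shrinking. Pass to the unramified extension of $K$ of degree $nj$, with $j$ large in terms of $n$. This replaces $\Phi$ by $\Phi^{nj}$. The matrix $\Psi=(\det\Phi/\det\Psi_1)^j\,\Psi_1^{nj}$ is compatible with $N$. Moreover $c=\Psi\Phi^{-nj}$ lies in $\SL_n(A)$ and equals 1 at both points.

After shrinking, $c$ has a Gauss decomposition. We pass to an irreducible finite cover on which the finitely many relevant functions vanishing at $y_0,y_1$ become squares. Write $e_{ab}(x)$ for the elementary matrices. The identities
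\begin{gather*}
e_{ab}(x^2)=[e_{ak}(x),e_{kb}(x)],\\
\diag(v,v^{-1})=e_{21}(-x/v)\,e_{12}(x)\,e_{21}(x)\,e_{12}(-x/v)\qquad(v=1+x^2)
\end{gather*}
show that $\diag(c,c)$ is a product of upper and lower unipotent $2\times2$ block matrices which equal 1 at both points. Their number is bounded in terms of $n$. Allowing trivial factors, we may index them by the $\sigma$ in cyclic order.

Write $X_\sigma=X'_\sigma X''_\sigma$ according to the divisors of $u'$ and $u''$. Let $H'$ be large. If the factor with index $\sigma$ is lower triangular, put $\Delta'_\sigma=\diag(u'^{H'},1)$ and $\Delta''_\sigma=\diag(1,u''^{H'})$. Otherwise interchange the two diagonal entries of both matrices. The products $\Delta'_\sigma\Delta''_\sigma$ define a sum $J_2$ of two crystalline characters. Consider
\[
\tilde X_\sigma=(X'_\sigma\otimes\Delta'_\sigma)\,g_\sigma\,(X''_\sigma\otimes\Delta''_\sigma),
\]
where $g_\sigma$ is a block unipotent matrix over $A$ of the given shape.

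At $u=0$, moving $g_\sigma$ past $\Delta'_\sigma$ multiplies its off-diagonal block by $u'(0)^{-H'}$. Moving it further to the left of the cyclic product changes its size by a factor bounded independently of $H'$, since $|u'(0)|=|u''(0)|$. For large $H'$ we can therefore choose $g_\sigma\equiv1\bmod pA^\circ$, equal to 1 at both points, such that the cyclic product of the $\tilde X_\sigma(0)$ is $\Psi\otimes\Phi_{J_2}$. This matrix is compatible with $N\otimes1$. The family $\tilde X$ has constant elementary divisors and specializes to the modules of $V_i\otimes J_2$. It is uniformizable, because it is congruent to a tensor product of uniformizable families. We rename it $X$, and adapt $V_i$, $N$ and $n$ accordingly.

\subsection{The Hodge filtration}

So far we only have representations of the Galois group of $K(\pi^{1/p^\infty})$. We now approximate them by semi-stable ones.

Let $\mathfrak t\in A_{\inf}$ be Kisin's period, for which $\varphi(\mathfrak t)$ is a unit times $[\varepsilon]-1$. The usual estimate $|\varphi(x)|=|x|^p$, applied modulo successive powers of $p$, shows that $Y$ and $\mathfrak t^hY^{-1}$ have entries in $\mathbb{A}$ for large $h$. So $Y$ is invertible over $B^+=B^+_\dR\hot A$. Dwork's trick gives a matrix $T$ on the open unit disc with $T(0)=1$ and $X\varphi(T)=TX(0)$, and $\varphi(T)$ is invertible for $|u|\leq|\pi|$.

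Let $D$ be the $(\varphi,N)$-module over $W\otimes A$ with Frobenius $\varphi(X(0))$ and the operator $N$ of section 4.2. Multiplying $\varphi(YT)$ by the exponential of $\log[\pi^\flat]\,N$, with the appropriate sign, gives an isomorphism
\[
\Pi:\ D\hot_W B_{\rm st}\longrightarrow A^n\hot B_{\rm st}
\]
which commutes with $\varphi$ and $N$. (We build $B_{\rm st}$ from $B_{\max}$.) At $y_i$ it is the comparison isomorphism of $V_i$ \cite[section 2.1]{K}.

The lattice $\Xi=\Pi^{-1}(B^+)^n$ has constant position $-\mu$ relative to $D\otimes B^+$, where $\mu$ now denotes the labelled weights. The flag which it induces modulo $t$ is defined over $K\otimes A$. After shrinking, this flag lies in one big cell. Then $\Xi=\gamma t^{-\mu}(B^+)^n$ for a unipotent triangular matrix $\gamma$, whose entries are unique modulo suitable powers of $t$. At $y_i$ the lattice comes from the Hodge filtration, so we can take $\gamma(y_i)$ to be $K$-rational.

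By a theorem of Colmez \cite{Cz}, $\bar K$ is dense in $B_\dR^+$. So we can approximate $\gamma$ by a unipotent triangular matrix $\gamma'$ over $K'\otimes A$, with $K'/K$ finite and $\gamma'(y_i)=\gamma(y_i)$. It defines a filtration of type $\mu$ on $D_{K'}$ and a $G_{K'}$-stable lattice $\Xi'$. We have $\Pi\,\Xi'=\delta(B^+)^n$ for $\delta=\Pi\gamma'\gamma^{-1}\Pi^{-1}$. Here $\det\delta=1$, and for some fixed $h$ the matrix $\delta\in t^{-h}M_n(B^+)$ is as close to 1 modulo $t^h$ as we like.

Put $P=(B_e\cap t^{-h}B_\dR^+)\hot A$, and let $s$ be a continuous linear section of $B^+_\dR/t^{2h}\to B^+_\dR/t^h$. By the fundamental exact sequence, the map
\[
P^n\oplus(B^+/t^h)^n\longrightarrow(t^{-h}B^+/t^hB^+)^n,\qquad(x,b)\mapsto x-s(b)
\]
is a split surjection of Banach $A$-modules with kernel $A^n$. The kernel of the perturbation $x-\delta s(b)$ therefore has a nearby basis. This gives $\beta\in M_n(P)$ close to 1, with $\beta(y_i)=1$ and $\delta^{-1}\beta\in M_n(B^+)$. Its determinant lies in $(B_e\cap B_\dR^+)\hot A=A$, and it is a unit because it is close to 1.

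So the columns of $\Pi^{-1}\beta$ form a basis both of $\Xi'$ and of $(D\hot B_{\rm st})^{\varphi=1,N=0}$. The intersection of these two modules is thus free of rank $n$ over $A$. It carries a continuous action of $G_{K'}$, its fibres are semi-stable of weight $\mu$, and it specializes to $V_i$ at $y_i$.

Finally, the characters in $J_1$ and $J_2$ may be twisted from the outset by unramified characters congruent to 1. A general such twist makes the tensor products generic. With $J=J_1\otimes J_2$ we have proved

\textbf{Proposition 2.}\newline
Let $V_0,V_1$ be generic de Rham representations of $G_K$ with the same labelled Hodge-Tate weights and Jordan type. Over a finite extension of $K$ there is a sum $J$ of four crystalline characters such that $V_0\otimes J$ and $V_1\otimes J$ are generic and linked. The weights of $J$ at each embedding can be taken arbitrarily far apart.

\subsection{Tensoring with induced representations}

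We say that two sets of $n$ distinct integers \emph{match} if they are equal, or if the $n^2$ sums of an element of each are distinct. A spread weight matches weight 0, and every weight matches all sufficiently spread ones.

Let $n$ be even and $F$ a CM field. Let $S$ be a finite set of places of $F^+$ which contains those above $p$ and splits in $F$, and choose a place above each. For $v\in S$, let $V_{0,v},V_{1,v}$ be pure $n$-dimensional representations of the same Jordan type, regular with matching weights if $v\mid p$.

For $v\mid p$, tensor each of them with a general sum of $n$ crystalline characters having the weights of the other. At embeddings where the weights are equal, use a common widely spaced set instead. The two products are generic and have the same regular weights, so Proposition 2 applies. For each $i$ this specifies the weights of $4n$ local characters. Only these weights matter, because twisting the summands by potentially unramified characters gives a linked representation.

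Make a soluble base change which realizes the necessary local extensions, and choose a cyclic CM extension $M/F$ of degree $4n$ which splits above $S$. There are characters $\theta_i$ of $G_M$ with $\theta_i\theta_i^c=\varepsilon^{n-4n^2}$ which have the specified weights at the places above $v$, in any order we choose \cite[Appendix A.2]{BLGGT}. After twisting by characters of finite order, $\bar\theta_0=\bar\theta_1$ is any prescribed character with this duality. Put $I_i=\Ind_M^F\theta_i$.

By a preliminary base change, we can repeat one $p$-adic place so often that all orders are used. The Hodge-Tate cocharacters then show that the Zariski closure of $I_i(G_M)$ contains the diagonal torus $T_0$ of $\SL_{4n}$. Take $M$ disjoint from $F(\zeta_{p^\infty})$. Forming commutators shows the same for $I_i(G_{M(\zeta_{p^\infty})})$.

Suppose that $\rho$ is large and regular, with derived monodromy group $G$. Modulo scalars, the closure of $(\rho\otimes I_i)(G_{F(\zeta_{p^\infty})})$ then contains $G\times T_0$ and permutes the $4n$ blocks cyclically. A general element in each coset of $T_0$ has distinct eigenvalues, and so does its tensor product with a general element of $G$. We obtain

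\textbf{Lemma 3.}\newline
After a soluble base change there are congruent polarized representations $I_0,I_1$, induced from characters of a cyclic CM extension of degree $4n$, such that $V_{0,v}\otimes I_0$ and $V_{1,v}\otimes I_1$ are linked for all $v\in S$, and regular for $v\mid p$. If $\rho$ is large and regular, then $\rho\otimes I_i$ satisfies $(*)$.

\section{The lifting theorem}

Let $p$ be any prime and $F\not\subset F^+(\zeta_{p^\infty})$ a CM field. Let $r_0,r_1$ be polarized representations with the same reduction, which satisfy $(*)$ and are linked at all finite places. We assume that $r_0$ is automorphic and prove that $r_1$ is automorphic.

All soluble base changes will be split at enough places to preserve these hypotheses. We may assume that $F/F^+$ is unramified and $4\mid[F^+:\Q]$. We may also assume that both $r_i$ are unramified outside a set $S$ of split places, which contains the places above $p$ and an auxiliary place to make the level neat. For $v\in S$, the two restrictions are conjugate to points of one component $\mathcal{C}_v$ of a lifting ring, semi-stable if $v\mid p$.

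\subsection{A path over the cyclotomic tower}

Put $\Lambda=\cO[[z]]$, with points $y_0:z=0$ and $y_1:z=\varpi$. The pair $(r_0,r_1)$ is a representation over $\Lambda/(z^2-\varpi z)$. Let $F^+_\infty$ be the cyclotomic $\Z_p$-extension of $F^+$, and let $\Gamma$ be the image of $G_{F_\infty^+}$. As a compact $p$-adic Lie group, $\Gamma$ is topologically finitely generated and has finitely many classes of involutions. The image of a complex conjugation is given by a symmetric matrix, so it lifts to an involution over $\Lambda$.

Consider the closed subgroups of $\cG_n(\Lambda)$ with multipliers in $\cO^\times$ which map onto $\Gamma$, and in which the images of the complex conjugations lift to involutions. By compactness there is a minimal one, say $\tilde\Gamma$. It is topologically finitely generated, and its kernel over $\Gamma$ is a pro-$p$ group.

The group $G_{F_\infty^+}$ has virtual $p$-cohomological dimension at most one. More precisely, by Poitou-Tate duality along the tower, $\HH^2$ of a finite $p$-primary module is detected at the real places, and classes in $\HH^1$ can be prescribed there. We can thus lift $G_{F_\infty^+}\to\Gamma$ step by step to $\tilde\Gamma$, sending the complex conjugations into chosen classes of involutions. By minimality, the lift $r_\Lambda$ is surjective. In particular, $\rho_\Lambda(G_{F(\zeta_{p^\infty})})$ has finitely many topological generators $\gamma_1,\dots,\gamma_s$.

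A tuple $x\in M_n^s$ defines a cocycle $g\mapsto x(g)$ on the words in the $\gamma_j$. For a finite set $\cW$ of words we get a complex
\begin{equation}\label{cx}
\Lambda\to M_n(\Lambda)\to M_n(\Lambda)^s\to\Lambda^{\cW},
\end{equation}
given by the scalars, the coboundaries and $x\mapsto(\tr x(g)g)_{g\in\cW}$.

By $(*)$, the words with distinct eigenvalues at both $y_i$ are Zariski dense. A first order deformation of $\rho_i$ with constant trace on these words therefore has constant trace everywhere, so it is trivial. Hence we can choose a finite set $\cW$ of such words which spans $M_n$ and makes \eqref{cx} exact at both points, in characteristic zero. Then there is an $f\in\Lambda$, non-zero at both points, such that over $\Lambda[1/f]$ the complex \eqref{cx} is split exact, $\cW$ spans $M_n$, and the discriminants of its elements are units.

Take an irreducible finite cover of the open disc on which the characteristic polynomials of $\cW$ split, and remove the zeros of $f$. Form its product with the rigid spaces $\mathcal{C}_v\times\GL_n$ for $v\in S$. The result is an irreducible Stein space. It carries local families $\rho_v$, obtained by conjugating the universal lifts by the factors $\GL_n$. We lift $y_0,y_1$ to points at which $\rho_v$ equals $\rho_i|_{G_v}$.

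From the Stein exhaustion we choose a reduced affinoid $A$ and an affinoid domain $A'$, both containing the two points, such that the restriction $A\to A'$ is compact. Let $\fJ\subset A^\circ$ be the ideal of the two points, and put $A_k=A^\circ/p^k\fJ$. Fix $c$ such that $p^c$ clears all denominators in the three properties of $\cW$ over $A^\circ$.

Now let $k_0$ be any integer. The reduction of $r_\Lambda$ to $A^\circ/p^{k_0}$ has finite image. So it extends to a finite layer of the tower, compatibly with $(r_0,r_1)$. Over this layer, choose a soluble totally real extension $L^+$ which makes the reduction trivial at all places where it ramifies and above $S$, and which makes each $\rho_v$ congruent to 1 modulo $p^{k_0}$. Put $L=L^+F$, and keep the name $S$ for the places above $S$. Since $\fJ\cap p^{k_0}A^\circ=p^{k_0}\fJ$, we obtain
\[
r:G_{L^+,S}\to\cG_n(A_{k_0})
\]
which specializes to $r_0$ and $r_1$, and which equals $\rho_v$ at each $v\in S$. By splitting enough places in $L^+$, we ensure that $\rho(G_{L(\zeta_{p^\infty})})$ is still generated by the $\gamma_j$ modulo $p^{k_0}$. The main point is that $c$ depends neither on $k_0$ nor on $L$.

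\subsection{Auxiliary primes}

Let $m\leq k_0$, and put $\cM=\ad r\otimes\fJ/p^m\fJ$. This module is a union of finite Galois modules, so Poitou-Tate duality applies to it and its compact Tate dual $\cM^*$. All cocycles of $G_{L^+,S}$ with values in $\cM^*$ factor through one finite quotient. We enlarge this quotient so that $r\bmod p^{k_0}$ also factors through it.

Consider the elements of this quotient which come from $G_{L(\zeta_{p^\infty})}$ and map to an element of $\cW$ modulo $p^{k_0}$. For each $\nu\geq k_0$, let $Q_\nu$ contain one place $w$ for each such Frobenius element, split in $L$ and of norm $1\bmod p^{2\nu}$. The size of $Q_\nu$ does not depend on $\nu$. If $g\in\cW$ belongs to $w$, let $\mathcal{L}_w\subset\HH^1(G_w,\cM)$ consist of the classes $\sum_{j<n}\chi_jg^j$ with $\chi_j\in\mathrm{Hom}(G_w,\fJ/p^m\fJ)$.

Let $y\in\HH^1(G_{L^+,S\cup Q_\nu},\cM^*)$ be orthogonal to all $\mathcal{L}_w$. We claim that $p^Cy=0$, where $C$ depends only on $c$. In the proof we multiply $y$ by $p^c$ a bounded number of times.

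Orthogonality means that $\tr(y(h)g^j)=0$ for all $h\in G_w$ and all $j$. If $h$ lies in inertia, then $y(h)$ commutes with $g$, so it is killed by the discriminant of $g$. We may thus assume that $y$ is unramified at $Q_\nu$. By the choice of $Q_\nu$, we then have $\tr(y(h)\rho(h))=0$ for every $h\in G_{L(\zeta_{p^\infty})}$ which maps into $\cW$.

Choose lifts of the $\gamma_j$ to $G_{L(\zeta_{p^\infty})}$. By \eqref{cx}, we may assume that $y$ vanishes on them. If $h\in G_{L(\zeta_{p^\infty})}$ has trivial image, comparing a lift of $g$ with its product by $h$ gives $\tr(y(h)g)=0$ for all $g\in\cW$. As $\cW$ spans, we may assume that $y$ vanishes on all of $G_{L(\zeta_{p^\infty})}$.

So $y$ is inflated from the abelian group $\mathrm{Gal}(L(\zeta_{p^\infty})/L^+)$, with values in the invariants. By \eqref{cx}, these are scalar up to $p^c$. The non-trivial automorphism of $L(\zeta_{p^\infty})/L^+(\zeta_{p^\infty})$ acts by $-1$ on the scalars and trivially on cohomology. Hence $2p^cy=0$, which proves the claim.

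By duality, $p^C$ kills the locally trivial classes in $\HH^2(G_{L^+,S\cup Q_\nu},\cM)$. It also kills the cokernel of
\begin{equation}\label{loc}
\HH^1(G_{L^+,S\cup Q_\nu},\cM)\to\bigoplus_{v\in S}\HH^1(G_v,\cM)\oplus\bigoplus_{w\in Q_\nu}\HH^1(G_w,\cM)/\mathcal{L}_w .
\end{equation}

\subsection{Successive approximation}

We may assume $C\geq c$. We now fix $m=2C+1$, then $k_0=2m$, and then $L$. For $w\in Q_\nu$, lift $\rho(\Frob_w)$ to $g_w\in\GL_n(A^\circ)$. By Hensel's lemma its characteristic polynomial $P_w$ splits over $A^\circ$, with roots whose differences divide $p^c$. Put $\mathcal{T}_w=A^\circ[x]/(P_w)$, and map it to $M_n(A^\circ)$ by $x\mapsto g_w$.

Call a polarized representation of $G_{L^+,S\cup Q_\nu}$ over $A_k$ \emph{good} if it is congruent to $r$ modulo $p^m\fJ$ and satisfies the following conditions, up to conjugation by matrices which are 1 modulo $p^m\fJ$. At $v\in S$ it equals $\rho_v$. At $w\in Q_\nu$ it comes from a homomorphism to $(\mathcal{T}_w\otimes A_k)^\times$, congruent modulo $p^m\fJ$ to the unramified one with $\Frob_w\mapsto x$. Thus $r$ is good.

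Suppose we have a good representation over $A_k$, where $k_0\leq k\leq\nu$. Its restrictions to $S$ and $Q_\nu$ have lifts of the same kind to $A_{k+m}$, and the complex conjugations lift as well. So the obstruction to lifting it to $A_{k+m}$ is locally trivial, and it is killed by $p^C$. This means that its reduction to $A_{k-C}$ lifts to $A_{k-C+m}$.

Locally, the new representation differs from the good lifts by $p^{k-C}$ times cocycles with values in $\cM$. Their multiples by $p^C$ lie in the image of \eqref{loc}. Correcting by $p^{k-2C}$ times a global cocycle thus gives a good representation over $A_{k-2C+m}=A_{k+1}$.

By induction there is a good representation $r_\nu$ over $A_\nu$. The roots of $P_w$ give characters $\chi_{w,1},\dots,\chi_{w,n}$ of $G_w$ whose sum is the trace of $\rho_\nu$. They are unramified at $y_0$ and $y_1$.

\subsection{Deforming an eigenform}

We use the definite unitary group for $L/L^+$ and the set-up of \cite[section 4]{NT1}. Let $\mathcal{S}$ be the $\cO$-module of algebraic modular forms of the weight of $r_0$, localized at the maximal ideal of $\bar r_0$. The level is neat, Iwahori above $p$, hyperspecial outside $S$, and such that $\mathcal{S}$ contains an eigenform $f_0$ for $r_0$.

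Let $\mathcal{S}^0_\nu$ be the same module with Iwahori level at $Q_\nu$. Let $\mathcal{S}_\nu$ be the module with Taylor-Wiles level at $Q_\nu$, and $\Delta_\nu$ its group of diamond operators. Then $\mathcal{S}_\nu$ is free over $\cO[\Delta_\nu]$, with coinvariants $\mathcal{S}_\nu^0$. It carries characters $t_{w,1},\dots,t_{w,n}$ of the Weil group at $w\in Q_\nu$, with values in commuting Hecke operators. They give the diamond operators on inertia, and their sum is the Galois trace.

Consider the ring of conjugate self-dual pseudodeformations which are unramified outside $S\cup Q_\nu$ and semi-stable above $p$, with weights in a fixed interval. It acts on $\mathcal{S}_\nu$. It also maps to $A^\circ/p^\nu$ through $r_\nu$, since the $\rho_v$ above $p$ come from semi-stable lifting rings. By \cite[section 2.4]{NT1}, it has a number of topological generators bounded independently of $\nu$. Moreover, up to a bounded power of $p$, its derivations at $r_0$ come from classes in $\HH^1(G_{L^+,S\cup Q_\nu},\ad r_0/p^\nu)$ which are torsion semi-stable above $p$.

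The $\chi_{w,j}$ make $A^\circ/p^\nu$ an $\cO[\Delta_\nu]$-algebra. Let
\[
R_\nu\subset\mathrm{End}(\mathcal{S}_\nu/p^\nu)\times A^\circ/p^\nu
\]
be the $\cO[\Delta_\nu]$-algebra generated by the pseudodeformation ring and the pairs $(t_{w,j},\chi_{w,j})(\Frob_w)$. It has a bounded number of generators.

We claim that the $\cO[\Delta_\nu]$-derivations of $R_\nu$ at $y_0$ have bounded exponent. Let $y$ be the cocycle attached to a bounded multiple of a derivation. For $h$ in inertia at $w$, differentiating the formula for the trace of $h\,\Frob_w^j$ gives $\tr(y(h)\rho_0(\Frob_w)^j)=0$. So a bounded multiple of $y$ is unramified at $Q_\nu$. Such classes have bounded exponent, since otherwise a limit of them would contradict (C) (cf.\ \cite[section 2.4]{NT1}). The remaining generators of $R_\nu$ are roots of characteristic polynomials whose discriminants have bounded valuation. This proves the claim.

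Let $I$ be the kernel of $R_\nu\otimes_{\cO[\Delta_\nu]}A^\circ/p^\nu\to A^\circ/p^\nu$. Its fibre at $y_0$ is dual to the module of derivations. Hence its Fitting ideal contains an element $\eta_\nu$ with value $p^e$ at $y_0$, where $e$ does not depend on $\nu$. As the Fitting ideal annihilates $I$, every element of
\[
\eta_\nu\big(\mathcal{S}_\nu\otimes_{\cO[\Delta_\nu]}A^\circ/p^\nu\big)
\]
is an eigenvector for $R_\nu$, with the eigenvalues given by $r_\nu$. The module in brackets is free over $A^\circ/p^\nu$, and its fibres at both $y_i$ are $\mathcal{S}_\nu^0/p^\nu$.

Fix a non-principal ultrafilter, and let $\mathbf{S}$ be the space of bounded sequences in the $\mathcal{S}^0_\nu[1/p]$ modulo those with limit zero. The norms of the places in $Q_\nu$ tend to 1 $p$-adically. So the Iwahori-Hecke algebras define an action on $\mathbf{S}$ of a product of groups $\Z^n\rtimes S_n$. Summation over the symmetric groups maps $\mathbf{S}$ to the finite-dimensional space $\mathcal{S}[1/p]$.

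Let $\alpha_{w,j}$ be the value of $\chi_{w,j}(\Frob_w)$ at $y_0$. Then
\[
f_\nu=\prod_{w}\prod_{j\neq k}\big(t_{w,j}(\Frob_w)-\alpha_{w,k}\big)f_0
\]
is an eigenvector at $y_0$. Its class in $\mathbf{S}$ is non-zero. Indeed, $f_0$ is invariant under the symmetric groups, and these permute its components in the eigenspaces transitively. Lift $f_\nu$ to the free module above and apply $\eta_\nu$. We get eigenvectors $m_\nu$ whose values $p^ef_\nu$ at $y_0$ do not tend to zero.

Choose a coordinate of $m_\nu$ of maximal size at $y_0$, and lift it to $A^\circ$. Since $A\to A'$ is compact, these functions have a limit in $A'$, and it is non-zero. As $A'$ is a domain, the limit vanishes to finite order at $y_1$. Let $\mathfrak p\subset A$ be the ideal of $y_1$, and take $j$ minimal such that $m_\nu$ does not tend to zero modulo $\mathfrak p^{j+1}$. Apply a suitable linear form on $A/\mathfrak p^{j+1}$ to the coordinates. By the minimality of $j$, the result is a non-zero vector in $\mathbf{S}$ with the eigenvalues at $y_1$.

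The groups $\Z^n$ act on this vector by regular characters. So its translates under the symmetric groups are linearly independent. Their sum is a non-zero element of $\mathcal{S}[1/p]$ with the Hecke eigenvalues of $r_1$. Thus $r_1$ is automorphic over $L$, and hence over $F$.

Apply this result to the tensor products of Lemma 3, and remove the induced factors by (A). We obtain

\textbf{Theorem 4.}\newline
Let $p$ be any prime, $n$ even, and $F\not\subset F^+(\zeta_{p^\infty})$ a CM field. Let $r_0,r_1:G_{F^+}\to\cG_n(\cO)$ be polarized representations with the same reduction. Assume that both are large, de Rham, regular and pure, that their weights match at every embedding, and that they have the same Jordan type at every finite place. Then $r_0$ is automorphic if and only if $r_1$ is.

By (A), the same holds for symplectic representations of a totally real field.

\section{Changing a system}

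In this section $p$ is odd, and $\rho:G_\Q\to\GSp_4(\cO)$ is a $p$-adic member of a system whose members are almost all irreducible and symplectic. Symplectic lifts always have multiplier $\varepsilon^{-3}$.

\subsection{Local lifts}

Assume that $\bar\rho$ is irreducible, and choose $F'$ disjoint from the field which it cuts out. Descend to the fixed field of a decomposition group at $p$, and adjoin a real quadratic field split at $p$. So $\rho$ is automorphic over a totally real field of even degree which has a place $w$ with completion $\Q_p$, and over which $\bar\rho$ stays irreducible.

The cuspidal representation is of symplectic type. By \cite{Ta} it comes from the form of $\mathrm{SO}_5$ which is compact at infinity and split at all finite places. Any eigenform on this group with residual representation $\bar\rho$ gives a pure symplectic lift of $\bar\rho|_{G_{\Q_p}}$. For small level away from $w$, the algebraic modular forms localized at $\bar\rho$ depend exactly on the coefficient representation of $\mathrm{SO}_5(\Z_p)$. They are non-zero for some irreducible representation of $\mathrm{SO}_5(\F_p)$ in characteristic $p$.

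This irreducible representation occurs in the reduction of every algebraic representation of sufficiently spread highest weight. Indeed, away from the identity the Brauer character of the latter is negligible compared with its dimension.

If $\rho$ is crystalline of weight $(a,b)$ and $p$ is large compared with $a$, we can take the irreducible representation of highest weight $(a,b)$. It also occurs in the reduction of the principal series induced from the Teichm\"uller characters $(\omega^a,\omega^b)$. This shows

\textbf{Lemma 5.}\newline
If $\bar\rho$ is irreducible, then $\bar\rho|_{G_{\Q_p}}$ has pure crystalline symplectic lifts of all sufficiently spread weights. Suppose in addition that $\rho$ is crystalline of spread weight $(a,b)$, and that $p$ is large compared with $a$. Then there is also a pure potentially crystalline symplectic lift of weight 0, whose type consists of the four distinct characters $\omega^{\pm a},\omega^{\pm b}$.

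\subsection{Global lifts}

We follow \cite[sections 3.2 and 4.3]{BLGGT}. Assume that $\bar\rho(G_{\Q(\zeta_p)})$ is adequate, and let $S$ contain $p$ and the ramified primes. Choose a soluble CM field $F$, with $\zeta_p\notin F$ and $F\not\subset F^+(\zeta_{p^\infty})$, which preserves the residual image. We require that the places above $S$ split over $F^+$, and that $\bar\rho$ and $\bar\varepsilon$ are trivial there.

Prescribe a weight, and Jordan types above $S$. Above $p$ the Jordan type is to be trivial unless the weight is 0. Sums of twisted symmetric powers of Tate curves provide generic local lifts with these data, ordinary and semi-stable above $p$. The polarized deformation ring for the components through them has dimension at least one \cite{BG}. By \cite[Thm.\ 3.1.2]{BLGGT}, $\bar\rho$ has an ordinary automorphic lift over some extension of $F$. By (B) the ring is therefore finite over $\cO$. We get an ordinary lift $\rho^{\rm ord}$ over $F$ which is potentially automorphic. It is pure, so it has the prescribed Jordan types.

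Now let pure symplectic lifts $V_\ell$ of $\bar\rho|_{G_{\Q_\ell}}$ be given for $\ell\in S$, with $V_p$ regular and potentially crystalline. The symplectic deformation ring $R$ over $\Q$ for the components through the $V_\ell$ has dimension at least one \cite[Thm.\ B]{BG}. Take $\rho^{\rm ord}$ with the same weight and Jordan types, and apply Lemma 3 over a field where it is automorphic. For general $\bar\theta_i$, the representation $\bar\rho\otimes\bar I_i$ is adequate \cite[Lemma A.3.1]{BLGG}. The tensor product of the universal deformation with $I_1$ lies on the same local components as the automorphic representation $\rho^{\rm ord}\otimes I_0$. By (B), the deformation ring for these components is finite over $\cO$. The ring $R$ is finite over it (cf.\ \cite[Lemma 1.2.3]{BLGGT}). Hence $R$ has a point $\rho'$ of characteristic zero, and $\rho'$ is potentially automorphic by (B) and (A).

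Finally, suppose that the image of $\bar\rho$ contains $\Sp_4(\F_p)$. Then a lift $\rho^{\rm ord}$ is neither induced nor orthogonal up to similitudes, so it is large. Suppose that $\rho$ and $\rho'$ have weight 0 or spread weight. We compare each of them, by Theorem 4, with an ordinary lift of weight 0 and the same Jordan types. The two ordinary lifts are compared by (B). We conclude

\textbf{Proposition 6.}\newline
Assume that $\bar\rho(G_{\Q(\zeta_p)})$ is adequate. Then $\bar\rho$ has a lift $\rho'$ which belongs to a system, is unramified outside $S$, and lies on the component of $V_\ell$ for every $\ell\in S$. Suppose moreover that the image of $\bar\rho$ contains $\Sp_4(\F_p)$, that $V_p$ is crystalline of spread weight, and that $\rho$ has weight 0 or spread weight. If $\rho'$ is automorphic, then so is $\rho$.

\subsection{Moving on the eigenvariety}

Assume that $\rho$ is large, and automorphic over a field $F'$ in which $p$ splits completely. We consider two cases.
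\begin{enumerate}
\item[(a)] $\rho$ has weight 0, and at $p$ it is semi-stable with a single Jordan block.
\item[(b)] The inertial type at $p$ consists of four distinct powers of $\omega$.
\end{enumerate}
In both cases $\rho|_{G_{\Q_p}}$ has a self-dual, non-critical triangulation, whose parameter is regular in the sense of \cite{NT2}. In case (a) the representation is ordinary. In case (b) the four eigenlines form a symplectic frame, and one of the eight symplectic flags in this frame is opposite to the Hodge flag.

Choose a CM field $F$ which is soluble over $F'$, Galois over $\Q$, split at $p$, and suitable for a definite unitary group. The triangulation defines a point $x$ of the eigenvariety of a Galois invariant tame level. Tangent vectors at $x$ are trianguline deformations, and those of constant weight are de Rham \cite[Prop.\ 2.11 and proof of Thm.\ 2.24]{NT2}. By (C) the weight map is therefore \'etale at $x$.

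The types are tame, so the weight of $x$ is a limit of parallel self-dual algebraic weights $\kappa$ which are arbitrarily spread. Let $x_\kappa$ be the unique point of weight $\kappa$ near $x$. It is classical and crystalline, because slopes are locally constant. Its Galois representation is large, since it is close to $\rho$. By uniqueness, $x_\kappa$ is fixed by $\mathrm{Gal}(F/\Q)$.

For $g\in G_\Q$ there is a unique matrix near $\rho(g)$, with the same determinant, which intertwines this representation with its conjugate by $g$. These matrices extend it to a representation $\rho_\kappa$ of $G_\Q$. By uniqueness and continuity, $\rho_\kappa$ is conjugate to a symplectic representation close to $\rho$. At $\ell\neq p$ it lies on the unique local component through $\rho$.

In case (b), Theorem 4 applies to $\rho$ and $\rho_\kappa$. In case (a), suppose that all $\rho_\kappa$ are automorphic over $\Q$. They are ordinary of bounded tame level. Their limit $\rho$ is then a point of classical weight of the ordinary Hecke algebra over a fixed soluble CM field. It is automorphic by Hida's control theorem \cite{Ge}. Hence we have

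\textbf{Proposition 7.}\newline
In cases (a) and (b), $\rho$ is a limit of large members $\rho_\kappa$ of systems which are automorphic over $F'$. These systems are unramified at $p$, have spread weight, and have the inertial and Jordan types of $\rho$ at all other primes. If they are all automorphic over $\Q$, then so is $\rho$.

\section{The modularity of the threefolds}

\subsection{Systems unramified outside 2}

Let $\bar\rho:G_\Q\to\Sp_4(\bar\F_2)$ be unramified outside 2. In characteristic 2, the unipotent radical of a Borel subgroup of $\Sp_4$ is a central extension of one elementary abelian group by another. So wild inertia satisfies the laws $x^4=[x^2,y]=1$. These laws define the variety of groups generated by the dihedral group $D_4$ of order 8.

Let $K_1$ be the maximal tame subextension over $\Q_2^{\rm ur}$, of degree $e$. Its maximal pro-2 Galois group is free. So the wild extension lies in the compositum of the fields cut out by the homomorphisms $G_{K_1}\to D_4$. The two-dimensional representation attached to such a homomorphism is either a sum of quadratic characters, of slope at most $2e$, or it is induced from a quadratic character and has two equal slopes. In the second case its Swan conductor is at most $2e+4e$. Thus all slopes are at most $3e$.

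It follows that the upper ramification groups $G^u$ over $\Q_2$ vanish for $u>3$. The different has valuation $\int_{-1}^\infty(1-|G^u|^{-1})\,du<4$, so the root discriminant is less than 16. Poitou's bound (cf.\ \cite{MT}) for a field of degree $n$ reads
\[
\tfrac1n\log|\mathrm{disc}|\geq\gamma+\log4\pi-6.860404\,n^{-2/3},
\]
and it gives $n<100$. By Harbater \cite[section 2]{H}, a Galois extension of $\Q$ unramified outside 2 of degree less than 272 is a 2-extension. So $\bar\rho$ is unipotent. Consequently, every 2-adic representation into $\GSp_4$ or $\GL_2$ which is unramified outside 2 has a conjugate with trivial reduction.

Now let $\rho$ be a 2-adic member of a system unramified outside 2. Suppose that it has a large two-dimensional constituent. After a twist, Theorem 4 compares this constituent with a newform of large weight and level 1 or 2, according to the Jordan type at 2. So it is modular. As in section 3, it follows that $\rho$ is irreducible if the system has an irreducible member or is automorphic over $\Q$.

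There are four symplectic Jordan types, namely $(1^4)$, $(2,1^2)$, $(2^2)$ and $(4)$. By \cite{RSY}, each occurs at 2 for Siegel eigenforms of general type and arbitrarily large scalar weight $k$, which are Iwahori-spherical at 2 and unramified elsewhere. They have local types I, IIa, IIIa or VIa, and IVa, respectively. The 2-adic representation of such a form is irreducible by the above. It is not induced, because by semi-stability the inducing field would be unramified everywhere. So it is large. Its Hodge-Tate weights have gaps $k-2,1,k-2$, and for large $k$ they match any given spread weight. Lemma 1 and Theorem 4 now give

\textbf{Proposition 8.}\newline
A system of spread weight which is unramified outside 2 and has a large member is automorphic over $\Q$.

\subsection{Removing the odd primes}

We start with a system of weight 0 whose members are almost all irreducible and symplectic. We modify it in several steps. Each time, automorphy of the new system will imply that of the old one.

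For $\ell$ in a set of density one, the $\ell$-adic members are Fontaine-Laffaille and residually irreducible over $\Q(\zeta_\ell)$ \cite[Prop.\ 5.3.2]{BLGGT}. If the monodromy groups contain $\Sp_4$, we may also assume that the residual image has a normal subgroup $\Sp_4(\F_{\ell^k})$, by Larsen's theorem \cite[section 5.2]{BLGGT}. Below, the primes $\ell,t,\ell_1,t'$ are large primes of this kind.

To \emph{raise the level modulo $\ell$} means to apply Proposition 6, changing the local component only at a new prime. By \cite[Thm.\ 4.2.1]{BLGGT}, this does not affect automorphy over any totally real field $F'$ such that $\bar\rho$ is irreducible over $F'(\zeta_\ell)$. At a prime which splits in $\Q(\bar\rho,\zeta_\ell)$ we can prescribe the Steinberg type, or the type
\begin{equation}\label{type}
\chi\oplus\chi^2\oplus\chi^{-2}\oplus\chi^{-1},\qquad\chi\text{ of order }\ell .
\end{equation}

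\emph{Step 1.} We add one prime of each of these two types. By purity, the Steinberg prime makes all members large. The type \eqref{type} does not fit into $\mathrm{Sym}^3\SL_2$, so the monodromy groups contain $\Sp_4$. Let $S$ consist of 5 and the odd ramified primes.

\emph{Step 2.} By Larsen and Pink \cite[Thm.\ 0.2]{LP}, there is a $d\geq24$ with the following property. Every finite subgroup of $\GL_4(\bar\F_p)$ has normal subgroups $\Gamma_1\supset\Gamma_2\supset\Gamma_3$, where $\Gamma_1$ has index at most $d$, $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $p$, $\Gamma_2/\Gamma_3$ is abelian, and $\Gamma_3$ is a $p$-group. Let $K_d$ be the compositum of the finitely many Galois fields of degree at most $d$ which are unramified outside $S\cup\{2\}$.

Take $t\equiv1\bmod4$. By Chebotarev's theorem there is a prime $q$ which splits in $K_d$, has order 4 modulo $t$, and whose Frobenius modulo $t$ normalizes the diagonal torus as a Coxeter element. Note that $q\equiv1\bmod5$. We raise the level modulo $t$ with the irreducible representation at $q$ whose inertial eigenvalues are $\zeta_t^{\pm1},\zeta_t^{\pm q}$.

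\emph{Step 3.} Let $p\in S$, and consider the residual image $\Gamma$ of a $p$-adic member. Since $t>d$, every normal subgroup of index at most $d$ cuts out a subfield of $K_d$. So it contains the decomposition group at $q$, and it is irreducible. Hence $\Gamma$ is primitive, $\Gamma_3$ is trivial and $\Gamma_2$ is scalar.

By Steinberg's tensor product theorem, an irreducible four-dimensional symplectic representation of a product of groups of Lie type in odd characteristic comes from $\Sp_4$ or $\mathrm{Sym}^3\SL_2$. Inertia at $q$ excludes the second case. So $\Gamma$ has a normal subgroup $\Sp_4(\F_{p^k})$ of index prime to $p$. Here $k$ is large, because $t$ divides the order of this group. Thus the image over $\Q(\zeta_p)$ is adequate \cite{Gu}.

By Lemma 5 and Proposition 6, we can replace the system by one of spread weight which is unramified at $p$ and has the same types elsewhere. We do this for all $p\in S$. The resulting system is unramified outside $\{2,q\}$. The prime $q$ still forces its monodromy groups to contain $\Sp_4$.

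\emph{Step 4.} It remains to remove $q$. For this we need residual irreducibility modulo $q$, which we force by two more primes. Fix a field $F'$, linearly disjoint from $\Q(\zeta_{8q})$, over which the system is automorphic. All later systems will be automorphic over $F'$. We raise the level modulo a prime $\ell_1\nmid q-1$, with type \eqref{type} at a prime $s_1$ which splits in $F'$.

Consider the irreducible representations $G_\Q\to\GL_2(\bar\F_q)$ of determinant $\bar\varepsilon^{-3}$ whose conductor divides that of the system, and whose projective image has order divisible by $\ell_1$. By Serre's conjecture \cite{KW} there are only finitely many. Let $M$ be the compositum of the fields cut out by their projective images. These images are dihedral, $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$. So $\mathrm{Gal}(M/\Q)$ has no central chief factor of odd order.

Take a new prime $\ell$, and put $N=F'\cdot\Q(\bar\rho,\zeta_\ell)$ for an $\ell$-adic member $\rho$. As $\Sp_4(\F_{\ell^k})$ is perfect, the abelian subfields of $N$ lie in $F'(\zeta_{8\ell})$. So $N$ is disjoint from $\Q(\zeta_{qs_1})$, and the degree of $MN\cap\Q(\zeta_{qs_1})$ is a power of 2.

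We can thus choose $g_1\in G_{MN}$ whose images generate the odd parts of $\F_q^\times$ and $\F_{s_1}^\times$. Choose also $g_2\in G_N$ which is a non-residue modulo $q$ and has 2-power order on $M(\zeta_{qs_1})$. Let $s$ be a prime with Frobenius $g_1g_2$. It has the following properties.
\begin{enumerate}
\item It splits in $N$, and it is not an $\ell_1$-th power modulo $s_1$.
\item It is a non-residue modulo $q$, of order divisible by 5.
\item Its Frobenius has 2-power order in $\mathrm{Gal}(M/\Q)$.
\end{enumerate}
We raise the level modulo $\ell$ with the Steinberg type at $s$.

\emph{Step 5.} Let $\bar\rho$ now be the reduction of a $q$-adic member. Geometric Frobenius at $s$ has the eigenvalues $\pm(1,s,s^2,s^3)$. Consider the determinant of a constituent of $\bar\rho$. Its $\ell_1$-primary part is ramified only at $s_1$ and trivial at $s$, so it is trivial by property 1. In view of \eqref{type}, a reducible $\bar\rho$ must therefore have two constituents, with inertial characters $\chi^{\pm1}$ and $\chi^{\pm2}$ at $s_1$.

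These constituents are self-dual and not isomorphic, so both have determinant $\bar\varepsilon^{-3}$. One of them has eigenvalue ratio $s^3$ at $s$. It is unramified at $s$, because $s^3\neq s^{\pm1}$ modulo $q$. So it is one of the representations defining $M$, which contradicts properties 2 and 3. Hence $\bar\rho$ is irreducible.

If $\bar\rho$ were reducible over $\Q(\zeta_q)$, it would be isomorphic to its twist by the quadratic character modulo $q$. The eigenvalues at $s$ would then be stable under $-1$, contrary to property 2. Since $q\geq11$, the image over $\Q(\zeta_q)$ is adequate.

Lemma 5 and Proposition 6 give a congruent system of sufficiently spread weight which is unramified at $q$. Both systems have the same Jordan types, and their members are large because of $s$. So Theorem 4 compares them, both over $\Q$ and over $F'$.

\emph{Step 6.} Take a prime $t'$ which splits in $F'$. By the second part of Lemma 5, Proposition 6 and Theorem 4, we can return to weight 0, at the cost of a type with four distinct powers of $\omega$ at $t'$. The system is now ramified only at $2,s,s_1,t'$, and the last three primes split in $F'$.

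We apply case (a) of Proposition 7 at $s$. To each resulting system we apply case (b) at $s_1$, and then at $t'$. The required members are large by Lemma 1. All systems obtained at the end are automorphic by Proposition 8. Going back through the steps, we have proved

\textbf{Theorem 9.}\newline
Let $(\rho_\lambda)$ be a compatible system of representations of $G_\Q$ into $\GSp_4$ with multiplier $\varepsilon^{-3}$ and Hodge-Tate weights $0,1,2,3$. If almost all $\rho_\lambda$ are irreducible, then the system is attached to a self-dual cuspidal automorphic representation of $\GL_4$ over $\Q$.

\subsection{The $L$-series}

Let $U$ be one of the four-dimensional compatible systems of section 2. Suppose that it is absolutely reducible for some $\ell\geq5$. As in section 3, its constituents then come from newforms of weights 4 and 2. For every $\ell$ the representation is their direct sum, because both are non-degenerate for the cup product.

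Otherwise Theorem 9 applies. The cuspidal representation is of symplectic type. By \cite{A} and \cite{Sm}, it is the transfer of a paramodular newform of weight 3 whose level is the conductor. In both cases, local-global compatibility gives the equality of all Euler factors, including the bad ones. Hence we have

\textbf{Theorem 10.}\newline
Let $X$ be a smooth projective threefold over $\Q$ with $h^{3,0}=h^{1,2}=1$, for instance a Calabi-Yau threefold with $h^{1,2}=1$. Then $X$ is modular. More precisely,
\[
L(\HH^3(X),s)=L(f,s)\,L(g,s-1)\qquad\text{or}\qquad L(\HH^3(X),s)=L(\mathcal{F},s,\mathrm{spin}).
\]
Here $f$ and $g$ are newforms of weights 4 and 2, and $\mathcal{F}$ is a paramodular newform of general type and weight 3 whose level is the conductor of $\HH^3(X)$. In particular, the $L$-series is entire and satisfies the expected functional equation.

We return to the fibre products. If $\dim U=2$ in \eqref{dimU}, then $U$ comes from a newform of weight 4 by \cite{P}, and the case $\dim U=4$ has just been treated. The quotient $V$ in \eqref{UV} is induced from quadratic twists of elliptic curves over the fields of definition of the non-common cusps. For twists of $S_1(5)$ these fields are $\Q$ or $\Q(\sqrt5)$, over which all elliptic curves are modular \cite{BCDT}, \cite{FLS}. This gives

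\textbf{Theorem 11.}\newline
Let $\tilde W$ be a resolved fibre product of two semi-stable rational elliptic surfaces with section over $\Q$, such that $\#(S\cup S')+d\leq6$. Then $L(U,s)$ is the $L$-series of a newform of weight 4, or it has one of the two forms in Theorem 10. In particular, let $\pi$ be any automorphism of $\mathbb{P}^1_\Q$ for which $(S_1(5),pr)$ and $(S_1(5),\pi\circ pr)$ have at least two common cusps. Then the whole middle cohomology of their resolved fibre product is modular.

The automorphism $t\mapsto11-t$ gives the variety $\tilde W_1$ of \cite{S}, where the newform is identified and has level 55. The automorphisms $t\mapsto\lambda t$ with $\lambda\in\Q\setminus\{0,1\}$ give a family of Calabi-Yau threefolds with $h^{1,2}=1$, all of which are modular.

\end{document}
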